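\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,geometry}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{\Alph{assumption}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\DD}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\RR}{\mathcal R}
\newcommand{\sU}{\mathsf U}
\newcommand{\sV}{\mathsf V}
\newcommand{\sC}{\mathsf C}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\p}{\partial}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ou}{\overline u}
\newcommand{\app}{\mathrm{app}}
\newcommand{\lec}{\lesssim}
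\newcommand{\gec}{\gtrsim}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Anomalous dissipation near unstable vortex columns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the unforced $3$D Navier--Stokes equations near a vortex column that satisfies the Leibovich--Stewartson instability criterion. For a class of columns that includes the analytic, centrifugally unstable vortices without axial flow, we construct smooth, uniformly bounded solutions with the following property. They start within $\nu^N$ of the column in $H^N$, and during a time interval of unit length they dissipate energy at a rate bounded below independently of the viscosity $\nu$ and of $N$. The waiting time is of order $\log(1/\nu)$, and this order is optimal. For the other analytic columns that satisfy the criterion, such as the Batchelor vortex with $0<q<\sqrt2$, we obtain a rate of order $(\log(1/\nu))^{-3}$, and rates independent of $\nu$ occur in every $C^{1,\gamma}$ neighbourhood, $\gamma<1$. For the Euler equations, the same construction carries energy to any large frequency $k$ in time $O(\log k)$.
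\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A vortex column is a velocity field which, in cylindrical coordinates, reads
\begin{equation}\label{column}
\ou=V(r)e_\theta+W(r)e_z .
\end{equation}
For any profiles $V$ and $W$, it is a steady solution of the inviscid case $\nu=0$ of the Navier--Stokes equations
\begin{equation}\label{NS}
\p_tu+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \dv u=0 .
\end{equation}
Two standard examples are the shielded vortex $V=r\ee^{-r^2}$, $W=0$, and the \emph{Batchelor vortex} \cite{Ba}
\begin{equation}\label{batchelor}
V(r)=\frac qr\,(1-\ee^{-r^2}),\qquad W(r)=\ee^{-r^2}.
\end{equation}

Write $\Omega\coloneqq V/r$ and $\Gamma\coloneqq rV$. Leibovich and Stewartson \cite{LS} found by formal asymptotics that a column is unstable to short waves if, at some radius,
\begin{equation}\label{LS}
V\Omega'\big(\Omega'\Gamma'+(W')^2\big)<0 .
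\end{equation}
For $W=0$ this is Rayleigh's centrifugal criterion $(\Gamma^2)'<0$ \cite{Ra}. Albritton and O\.za\'nski \cite{AO} constructed the corresponding ring modes rigorously, under hypotheses that cover \eqref{batchelor} for $0<q<1.251$. They also proved that an unstable mode drives some Euler solutions a fixed distance away from the column in $L^\infty$. For columns that are spectrally stable, see Gallay and Smets \cite{GS}.

These instabilities are studied because they are expected to make the vortex turbulent. The basic quantitative sign of turbulence is \emph{anomalous dissipation}: the rate $\nu\|\nabla u\|_{L^2}^2$ stays of order one as $\nu\to0$, see \cite{Dr}. Nonlinear instability theorems give no information on this, because they follow a perturbation only until its \emph{gradient} is of order one. At that moment a wave of frequency $k$ has amplitude $1/k$, and the dissipation rate is still $O(\nu)$.

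In this paper we follow the short-wave instability until the \emph{velocity} of the wave is of order one, uniformly in $k$. For general columns this holds up to logarithmic factors. Our first result, Theorem~\ref{thm_transfer}, shows that very small smooth perturbations move the energy of the column to arbitrarily small scales. Our second and main result, Theorem~\ref{thm_diss}, shows that they produce anomalous dissipation. There is no force and no boundary, and the initial data converge smoothly to a steady state.

\subsection{The short-wave instability}

In cylindrical components, the Euler equations linearized at \eqref{column} are
\begin{equation}\label{defA}
(\p_t+\Omega\p_\theta+W\p_z)w+Aw+\nabla p=0,\qquad Aw\coloneqq\Big(-2\Omega w_\theta,\ \frac{\Gamma'}r w_r,\ W'w_r\Big).
\end{equation}
Suppose that \eqref{LS} holds at $r_0$, so that $\Omega'(r_0)\neq0$. The direction of the shear at $r_0$ and its normal are
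\[
\eta\coloneqq\frac{(0,r\Omega',W')}{|(0,r\Omega',W')|}\bigg|_{r=r_0},\qquad \xi\coloneqq(0,-\eta_z,\eta_\theta).
\]
In the orthonormal basis $(e_r,\xi,\eta)$, the matrix $A(r_0)$ becomes
\begin{equation}\label{defA0}
A_0U=(-\beta_1U_2-\beta_2U_3,\ \beta_1U_1,\ -\beta_3U_1),
\end{equation}
where $\beta_1=2\Omega\xi_\theta$, $\beta_2=2\Omega\eta_\theta$ and $\beta_3=-\eta_\theta\Gamma'/r-\eta_zW'$, all evaluated at $r_0$. A wave with wave vector $k\xi$ is not tilted by the shear at $r_0$. Incompressibility gives $U_2=0$, and the other components obey $\p_tU_1=\beta_2U_3$ and $\p_tU_3=\beta_3U_1$. The growth rate $\sigma_0>0$ is therefore given by
\begin{equation}\label{sigma0}
\sigma_0^2=\beta_2\beta_3=-\frac{2V\Omega'(\Omega'\Gamma'+(W')^2)}{(r\Omega')^2+(W')^2}\bigg|_{r=r_0}.
\end{equation}
This is an instance of the geometric optics of Lifschitz and Hameiri \cite{LH} and Friedlander and Vishik \cite{FV}. Viscosity lowers the rate to $\sigma_0-\nu k^2$, so the instability survives up to $k\sim\nu^{-1/2}$.

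\subsection{Transfer of energy to small scales}

We always assume that $\ou$ is bounded and that $\nabla\ou\in H^s(\R^2)$ for all $s$. Our other hypotheses are local.

\begin{assumption}\label{assA}
There is $r_0>0$ such that \eqref{LS} holds at $r_0$ and $V,W$ are real analytic near $r_0$.
\end{assumption}

The strongest conclusions hold when a single wave is untilted on a whole interval of radii.

\begin{assumption}\label{assB}
The functions $\Omega'$ and $W'$ are linearly dependent on a neighbourhood of $r_0$.
\end{assumption}

Both assumptions hold if $W=0$ and $V$ is analytic near a radius where $(\Gamma^2)'<0$. In particular they hold for every nonzero analytic column with no axial flow and zero total circulation. They also hold for the compactly supported column with $W=0$ and $V=r\exp(-1/(1-r^2))$ for $r<1$. For the Batchelor vortex we have $V\Omega'<0$ and $\Omega'\Gamma'+(W')^2=(4-2q^2)r^2+O(r^4)$, so Assumption~\ref{assA} holds whenever $0<q<\sqrt2$.

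Let $\T\coloneqq\R/2\pi\Z$. The fluid domain is $\DD=\R^2\times\T$. If $\ou$ is supported in $\{r<\pi\}$, we also allow $\DD=\T^3$. A solution on $[0,T]$ is called \emph{smooth} if $u-\ou\in C([0,T];H^s(\DD))$ for all $s$. We write $\mathsf P_{\geq\lambda}$ for the Fourier projection to frequencies of modulus at least $\lambda$.

\begin{thm}[Energy transfer]\label{thm_transfer}
Let $\ou$ satisfy Assumption~\ref{assA}. There are $c,C>0$, depending only on $\ou$, with the following property. Let $N\in\N$, let $k$ be sufficiently large depending on $N$, and let
\[
0\leq\nu\leq\frac{\sigma_0}{10k^2},\qquad T\coloneqq\frac{5(2N+1)}{4\sigma_0}\log k .
\]
Then \eqref{NS} has a smooth solution on $\DD\times[0,T]$ such that
\[
\|u(0)-\ou\|_{H^N}\leq k^{-N},\qquad \|u\|_{L^\infty(\DD\times[0,T])}\leq C,
\]
and, for all $t\in[T-1,T]$,
\begin{equation}\label{transfer}
\|\mathsf P_{\geq ck}(u(t)-\ou)\|_{L^2}^2\geq
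\begin{cases}c&\text{if Assumption~\ref{assB} holds},\\ c\,T^{-3}&\text{in general}.\end{cases}
\end{equation}
\end{thm}

The Euler equations are included. Thus, for every $s>0$, the smooth Euler solutions that start in any $C^\infty$ neighbourhood of $\ou$ reach arbitrarily large distances from $\ou$ in $H^s$. This applies to the Batchelor vortex with $0<q<\sqrt2$, and should be compared with the departure by a small fixed amount in \cite[Theorem~1.2]{AO}.

\subsection{Anomalous dissipation}

\begin{thm}[Anomalous dissipation]\label{thm_diss}
Let $\ou$ satisfy Assumption~\ref{assA}. There are $c,C>0$, depending only on $\ou$, with the following property. For every $N\in\N$ and every $\nu>0$ sufficiently small depending on $N$, there are a time $1\leq T\leq CN\log(1/\nu)$ and a smooth solution of \eqref{NS} on $\DD\times[0,T]$ such that
\[
\|u(0)-\ou\|_{H^N}\leq\nu^N,\qquad \|u\|_{L^\infty(\DD\times[0,T])}\leq C,
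\]
and, for all $t\in[T-1,T]$,
\begin{equation}\label{diss}
\nu\|\nabla u(t)\|_{L^2}^2\geq
\begin{cases}c&\text{if Assumption~\ref{assB} holds},\\ c\,T^{-3}&\text{in general}.\end{cases}
\end{equation}
The logarithmic waiting time is necessary: for small $\nu$, every smooth solution with $\|u(0)-\ou\|_{L^2}\leq\nu$ satisfies $\nu\int_0^t\|\nabla u\|_{L^2}^2\leq\nu^{1/3}$ for $t\leq c\log(1/\nu)$.
\end{thm}

Since $c$ does not depend on $N$, we may let $N\to\infty$ slowly as $\nu\to0$. Under Assumption~\ref{assB} this gives data that converge to $\ou$ in $C^\infty$, faster than any power of $\nu$, and solutions that lose a fixed amount of energy within one unit of time. The unperturbed column loses only $O(\nu T)$ over the whole interval $[0,T]$.

If the data need only lie in a given $C^{1,\gamma}$ neighbourhood, then \eqref{LS} alone gives a rate independent of $\nu$.

\begin{cor}[All Leibovich--Stewartson columns]\label{cor_all}
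Let $\ou$ satisfy \eqref{LS} at some radius, and let $0<\gamma<1$. Every $C^{1,\gamma}$ neighbourhood of $\ou$ contains a smooth column that satisfies Assumptions~\ref{assA} and~\ref{assB}. Hence, for all small $\nu$, it contains smooth data whose solutions satisfy $\nu\|\nabla u\|_{L^2}^2\geq c$ on a unit interval that ends by time $C\log(1/\nu)$. Here $c,C>0$ depend on the neighbourhood but not on $\nu$.
\end{cor}

Rescaling gives a statement on a fixed time interval.

\begin{cor}[Finite time]\label{cor_finite}
For every small $\nu>0$, there is a smooth solution of \eqref{NS} on $\T^3\times[0,T']$, with $T'\leq1$, such that
\[
\|u\|_{L^\infty}\leq C,\qquad \|\nabla u(0)\|_{L^\infty}\leq C\log(1/\nu),\qquad \nu\int_0^{T'}\|\nabla u\|_{L^2}^2\dd t\geq c ,
\]
where $c,C>0$ are absolute constants.
\end{cor}

The data in these results depend on $\nu$. We do not obtain anomalous dissipation from one smooth datum on a fixed time interval, which would require the Euler solution to become singular. We also do not know whether the factor $T^{-3}$ can be removed for data that converge smoothly to \eqref{batchelor}. Our solutions dissipate at the length scale $\nu^{1/2}$ and do not exhibit a Kolmogorov cascade.

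\subsubsection{Related work}

Bru\`e and De Lellis \cite{BD} proved anomalous dissipation for the \emph{forced} Navier--Stokes equations; see \cite{CP,Li} for recent developments. In that approach the force depends on $\nu$ and creates the small scales, and it is not uniformly smooth. Without a force, Jeong and Yoneda \cite{JY} proved enhanced dissipation for data that become rough as $\nu\to0$. To our knowledge, Theorem~\ref{thm_diss} is the first result that gives a dissipation rate independent of $\nu$ for the unforced equations with uniformly smooth data. Amplification by a background flow also underlies recent constructions of Euler singularities, see \cite{ABC} and the references there, and of nonunique Leray solutions \cite{HQSZ}. We use no results from those works.

In the fluid mechanics literature, Hall and Lakin \cite{HL} showed by formal asymptotics that short centrifugal waves can be strong enough to change the mean flow at leading order.

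\subsubsection{Ideas of the proof}

A wave of amplitude $\delta$ and frequency $k$ has a gradient of size $\delta k$, so errors may be amplified by a factor $\ee^{C\delta k}$. An expansion of finite order, as in Grenier's method \cite{Gr,AO}, cannot compensate for this. We need an exponentially accurate solution, and hence analyticity. We obtain it by summing the whole expansion in powers of the amplitude, as Grenier and Nguyen \cite{GN} did for Prandtl layers, in norms of Nagumo's type \cite{Na}. The term of order $j$ decays like $\ee^{j\sigma t}$ backward in time. Integration in time thus gains a factor $1/j$, which pays for one derivative.

There are two further difficulties. First, the wave must be confined to the unstable region, and this is incompatible with a uniform radius of analyticity. We let the radius shrink to the wavelength at the edges of the packet, and we compensate by a weight that makes the wave small there. Analyticity on wedge-shaped regions has been used for boundary layers in \cite{SC,KVW}. Second, the wave changes the mean flow, which then shifts the phase by a large amount. The phase must therefore be one of the unknowns, as in Cheverry's work on strong oscillations \cite{Ch}.

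Section~\ref{sec_transfer} contains the proof of Theorem~\ref{thm_transfer}. In Section~\ref{sec_diss} we deduce Theorem~\ref{thm_diss} and the corollaries.

\section{Proof of Theorem~\ref{thm_transfer}}\label{sec_transfer}

We translate time so that $t\in[-T,0]$. We set
\begin{equation}\label{parameters}
a\coloneqq\frac1{100},\qquad\sigma\coloneqq\frac45\sigma_0,\qquad\mu\coloneqq\nu k^2\in\Big[0,\frac{\sigma_0}{10}\Big],\qquad\text{so that}\quad\ee^{\sigma T}=k^{2N+1}.
\end{equation}
The width $\ell$ of the packet and the ratio $h$ of wavelength to width are
\[
\ell\coloneqq\begin{cases}\varepsilon&\text{if Assumption~\ref{assB} holds},\\ \varepsilon/T&\text{otherwise},\end{cases}
\qquad h\coloneqq\frac1{k\ell}\in\Big[\frac1k,\frac T{\varepsilon k}\Big].
\]
The final amplitude of the packet will be of order $\delta\ell$. We choose $\varepsilon$ small and then $\delta$ small, both depending only on $\ou$. After that we take $k$ large, depending on $\varepsilon$, $\delta$ and $N$. \emph{Implicit constants depend only on $\ou$, unless a subscript says otherwise.}

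The argument has six steps.
\begin{itemize}
\item Section~\ref{sec_frame}. We write \eqref{NS} in variables that move with the mean flow.
\item Section~\ref{sec_spaces}. We introduce the analytic spaces.
\item Section~\ref{sec_model}. We solve the linear problem with frozen coefficients.
\item Section~\ref{sec_packet}. We construct a growing linear wave packet.
\item Section~\ref{sec_profile}. We sum the nonlinear corrections.
\item Section~\ref{sec_conclusion}. We localize the result and compare it with an exact solution.
\end{itemize}

\subsection{The profile equation}\label{sec_frame}

Let $\ou^\nu(t)\coloneqq\ee^{\nu(t+T)\Delta}\ou$, where the heat flow is taken on $\R^2$. This is a vortex column at each time, with profiles $V^\nu=r\Omega^\nu$ and $W^\nu$. It solves \eqref{NS} with a radial pressure $\overline p^\nu$. Define
\[
x\coloneqq\frac{r-r_0}\ell,\qquad\varrho\coloneqq\frac r{r_0},\qquad m\coloneqq\lfloor kr_0\xi_\theta\rfloor,\qquad\alpha\coloneqq\lfloor k\xi_z\rfloor,\qquad\kappa\coloneqq\Big(0,\frac m{kr},\frac\alpha k\Big).
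\]
Given a real function $S(t,x)$, we use the phase
\begin{equation}\label{phase}
\zeta\coloneqq m\theta+\alpha z-\int_0^t(m\Omega^\nu+\alpha W^\nu)\dd t'-\frac S{h\varrho}.
\end{equation}
Its gradient is $\nabla\zeta=k(\kappa-ge_r)$, where
\begin{equation}\label{defg}
g\coloneqq g_0+\p_x(S/\varrho),\qquad g_0\coloneqq\frac1k\int_0^t\p_r(m\Omega^\nu+\alpha W^\nu)\dd t'.
\end{equation}
In cylindrical components, we make the ansatz
\begin{equation}\label{ansatz}
u=\ou^\nu+\ell\,w(t,x,\zeta),\qquad p=\overline p^\nu+\frac\ell kP(t,x,\zeta),
\end{equation}
with $w$ and $P$ of period $2\pi$ in $\zeta$. Our unknowns will be
\begin{equation}\label{defU}
U=Mw\coloneqq\varrho\,\big(w_r,\ (\kappa-ge_r)\cdot w,\ \eta\cdot w\big),\qquad\Pi\coloneqq(h\p_xP,\ \p_\zeta P,\ 0).
\end{equation}
We call any $\Pi$ of this form a \emph{gradient}. One has $\dv u=(h\varrho)^{-1}(h\p_xU_1+\p_\zeta U_2)$. Writing $\langle\cdot\rangle$ for the mean in $\zeta$, we therefore impose
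\begin{equation}\label{constraint}
h\p_xU_1+\p_\zeta U_2=0,\qquad\langle U_1\rangle=0 .
\end{equation}

The main part of the momentum equation is the operator
\[
\LL\coloneqq\p_t+A_0-\mu(h^2\p_x^2+\p_\zeta^2).
\]
To describe the rest, we set $\Xi\coloneqq h^{-1}(U_2-\p_tS)$ and form the two vectors
\begin{equation}\label{lists}
\begin{split}
\sU&\coloneqq\big(U,\ \p_\zeta U,\ \Pi,\ \mu\p_\zeta^2U,\ \mu h\p_xU,\ \mu h\p_x\p_\zeta U\big),\\
\sV&\coloneqq\big(U,\ \p_xU,\ \Xi,\ S,\ \p_xS,\ \p_x^2S,\ h^2\p_x^3S,\ \p_tS,\ \p_t\p_xS\big).
\end{split}
\end{equation}

\begin{lemma}[Structure of the equation]\label{lem_structure}
For arbitrary $U$, $P$ and $S$, the ansatz \eqref{ansatz} satisfies
\begin{equation}\label{structure}
\p_tu+u\cdot\nabla u+\nabla p-\nu\Delta u=\ell M^{-1}\Big(\LL U+\Pi-\big(\sC+\sQ(\sV)\big)\sU\Big)\qquad\text{for }|x|<7 .
\end{equation}
Here $\sC(t,x)$ is a matrix, and $\sQ$ is a matrix-valued polynomial of bounded degree with $\sQ(0)=0$. The matrix $\sC$ and the coefficients of $\sQ$ are continuous in $t\in[-T,0]$, holomorphic in the complex disc $|x|<7$, and real for real $x$. On this disc, $|\sC|\lec\varepsilon$ and the coefficients of $\sQ$ are $O(1)$.
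\end{lemma}

The proof is a computation, given in Appendix~\ref{app}. The only negative power of $h$ in \eqref{structure} is the one in $\Xi$. It will be removed by \eqref{constraint} and by our choice of $S$.

\subsection{Function spaces}\label{sec_spaces}

Define
\[
d(x)\coloneqq(1-|x|)_++\frac ha,\qquad E(x)\coloneqq\exp\Big(-\frac{a(|x|-1)_+}h\Big),\qquad\OO\coloneqq\{x+iy:|y|<a\,d(x)\}.
\]
Thus $\OO$ is a fixed rhombus over $(-1,1)$, thickened by a strip of half-width $h$. We may assume that $d\leq2$. For $p\in\{0,1,2\}$ the weights vary slowly on the scale $h$:
\begin{equation}\label{slow}
(d^pE)(x')\leq\ee^{3a|x-x'|/h}\,(d^pE)(x).
\end{equation}
In Sections~\ref{sec_spaces}--\ref{sec_profile}, the letter $z=x+iy$ denotes a point of $\OO$, and $\tau(z)\coloneqq|y|/(a\,d(x))\in[0,1)$. For $j\geq1$ and $f$ holomorphic on $\OO$, let
\[
|f|_{j,p}\coloneqq2^j\sup_{z\in\OO}\frac{(1-\tau(z))^{2j-p}\,|f(z)|}{d(x)^pE(x)} .
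\]
For $f$ continuous on $[-T,0]\times\OO$ and holomorphic in $z$, let $\|f\|_{j,p}\coloneqq\sup_t\ee^{-j\sigma t}|f(t)|_{j,p}$. Note that $|f|_{j,p-1}\leq2|f|_{j,p}$.

The Banach space $X_p$ consists of the families $f=(f_{j,n})_{j\geq1,\,|n|\leq j}$ of such functions with $f_{j,-n}=\overline{f_{j,n}}$ on the real axis and
\[
\|f\|_{X_p}\coloneqq\sum_{j,n}\|f_{j,n}\|_{j,p}<\infty .
\]
We write $X_p'$ for the subspace on which the components with $j=1$ vanish. For real $x$, a family represents the real function $\sum_{j,n}f_{j,n}(t,x)\ee^{in\zeta}$, which we also call $f$. Families are multiplied by convolution in $(j,n)$, and this corresponds to the product of functions. Since $E\leq1$,
\begin{equation}\label{algebra}
\|f\tilde f\|_{X_p}\leq\|f\|_{X_0}\|\tilde f\|_{X_p}\qquad\text{and}\qquad f\tilde f\in X_p'.
\end{equation}

\begin{lemma}[Cauchy estimates]\label{lem_cauchy}
For $p\in\{1,2\}$,
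\begin{equation}\label{cauchy}
|\p_xf|_{j,p-1}\lec j\,|f|_{j,p}.
\end{equation}
For $f\in X_p$ with $p\in\{0,1,2\}$, for real $x$, and for all integers $s,l\geq0$,
\begin{equation}\label{real}
|(h\p_x)^s\p_\zeta^lf(t,x,\zeta)|\lec_{s,l}\|f\|_{X_p}\,\ee^{\sigma t}E(x).
\end{equation}
\end{lemma}

\begin{proof}
Fix $z\in\OO$ and put $b\coloneqq(1-\tau(z))/(6j)$. Consider the disc of radius $ab\,d(x)$ about $z$. On this disc, $d$ and $E$ change by bounded factors, and
\[
\tau\leq\frac{\tau(z)+b}{1-ab}\leq\tau(z)+3b .
\]
Hence $1-\tau\geq(1-\tau(z))(1-\frac1{2j})$ on the disc, and $(1-\tau)^{-(2j-p)}$ increases by a factor of at most $4$. Cauchy's inequality gives \eqref{cauchy}. For real $z$ the radius is at least $h/(6j)$. The $(j,n)$ term in \eqref{real} is therefore bounded by a constant times $j^{s+l}2^{-j}\ee^{j\sigma t}E(x)\|f_{j,n}\|_{j,p}$, and we sum over $j$ and $n$.
\end{proof}

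For $n\neq0$, let $R_n\coloneqq(1-n^{-2}h^2\p_x^2)^{-1}$ on the real line.

\begin{lemma}[Convolution estimates]\label{lem_conv}
In each of the norms $|\cdot|_{j,p}$, we have the operator bounds
\[
\|R_n\|\leq1.04,\qquad\|h\p_xR_n\|\leq1.04|n|,\qquad\|\ee^{t\mu h^2\p_x^2}\|+(\mu t)^{1/2}\|h\p_x\ee^{t\mu h^2\p_x^2}\|\lec\ee^{\sigma_0t/100}
\]
for $t>0$, uniformly in $j$ and $n$. The term containing $(\mu t)^{1/2}$ is omitted when $\mu=0$.
\end{lemma}

\begin{proof}
To evaluate the holomorphic extensions at $z=x+iy$, we move the line of integration to the contour $z'=x'+iy\,d(x')/d(x)$, $x'\in\R$. This contour passes through $z$ and has slope at most $a$. Moreover $\tau$ is constant on it. We have
\[
R_nf(z)=\frac{|n|}{2h}\Big(\int_{-\infty}^z\ee^{-|n|(z-z')/h}f(z')\dd z'+\int_z^{\infty}\ee^{-|n|(z'-z)/h}f(z')\dd z'\Big).
\]
By \eqref{slow}, $\|R_n\|\leq(1+a^2)^{1/2}/(1-3a)\leq1.04$. The operator $|n|^{-1}h\p_xR_n$ is given by the same formula with the sign of the first integral reversed, so it obeys the same bound.

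Let $s\coloneqq t\mu h^2>0$. On the contour, the heat kernel is bounded by $(4\pi s)^{-1/2}\exp(-(1-a^2)|x-x'|^2/(4s))$. The remaining bounds follow from \eqref{slow} and the inequality
\[
\frac{3a|x-x'|}h\leq\frac{|x-x'|^2}{8s}+18a^2\mu t .\qedhere
\]
\end{proof}

\subsection{The frozen linear problem}\label{sec_model}

From now on, the correction to the phase is determined by $U$ through
\begin{equation}\label{defS}
S(t)\coloneqq\int_{-T}^tR_1\langle U_2\rangle\dd t' .
\end{equation}
In other words, the phase follows the mean flow smoothed at the scale of the wavelength. With this choice, $\sV$ is a linear function of $U$.

\begin{lemma}[Control of the phase]\label{lem_phase}
If $U\in X_2$ satisfies \eqref{constraint} term by term, then $\|\sV\|_{X_0}\lec\sum_{j,n}j\|U_{j,n}\|_{j,2}$.
\end{lemma}

\begin{proof}
Fix $(j,n)$, omit it from the notation, and normalize $j\|U\|_{j,2}=1$. By \eqref{cauchy}, $\|\p_xU\|_{j,1}\lec1$. If $n\neq0$, then $S=0$, and \eqref{constraint} gives $\Xi=in^{-1}\p_xU_1$. This settles the case $n\ne0$.

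Let $n=0$. Since $h^2\p_x^2R_1=R_1-1$, we have
\[
\Xi=-(h\p_xR_1)\p_xU_2,\quad\ \p_tS=R_1U_2,\quad\ \p_t\p_xS=R_1\p_xU_2,\quad\ \p_t(h^2\p_x^3S)=(R_1-1)\p_xU_2 .
\]
By Lemma~\ref{lem_conv}, all four are $O(1)$ in $\|\cdot\|_{j,1}$. Integration from $-T$ gains a factor $1/(j\sigma)$. Hence $S$, $\p_xS$ and $h^2\p_x^3S$ are $O(1/j)$ in $\|\cdot\|_{j,1}$. A second use of \eqref{cauchy} gives $\|\p_x^2S\|_{j,0}\lec1$.
\end{proof}

\begin{lemma}[Solvability of the frozen problem]\label{lem_model}
For every $F\in X_2'$ there are $U,\Pi\in X_2'$, depending linearly on $F$, such that $\Pi$ is a gradient, \eqref{constraint} holds term by term, and
\[
\LL U+\Pi=F,\qquad U(-T)=0 .
\]
They satisfy $\|\sU\|_{X_2}+\|\sV\|_{X_0}\lec\|F\|_{X_2}$.
\end{lemma}

\begin{proof}
Fix $j\geq2$ and $|n|\leq j$. On the $n$th harmonic, the projection onto solutions of \eqref{constraint} along gradients is
\[
\PP_n=\begin{pmatrix}R_n&in^{-1}h\p_xR_n&0\\ in^{-1}h\p_xR_n&1-R_n&0\\0&0&1\end{pmatrix}\quad(n\neq0),\qquad\PP_0=\begin{pmatrix}0&0&0\\0&1&0\\0&0&1\end{pmatrix}.
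\]
These operators are uniformly bounded by Lemma~\ref{lem_conv}. If $U$ satisfies \eqref{constraint}, then $(-U_2,U_1,0)$ is a gradient. By \eqref{defA0}, we then have
\[
-\PP_nA_0U=B_nU\coloneqq\PP_n(\beta_2U_3,\ 0,\ \beta_3U_1).
\]
Using $\beta_2\beta_3=\sigma_0^2$, one checks that $B_n^3=\sigma_0^2R_nB_n$ for $n\neq0$ and that $B_0^2=0$. The exponential series therefore gives $\|\ee^{tB_n}\|\lec\ee^{1.02\sigma_0t}$.

All these operators commute with the heat semigroup, so a solution is
\[
U(t)\coloneqq\int_{-T}^t\ee^{(t-s)\mu(h^2\p_x^2-n^2)}\ee^{(t-s)B_n}\PP_nF(s)\dd s,\qquad\Pi\coloneqq(1-\PP_n)(F-A_0U).
\]
The propagator over a time $s$ is $O(\ee^{(1.1\sigma_0-\mu n^2)s})$. Since $j\geq2$, we have $j\sigma-1.1\sigma_0\geq j\sigma_0/4$. Integrating in time and using Lemma~\ref{lem_conv}, we obtain
\[
(j+\mu n^2)\|U\|_{j,2}+\mu^{1/2}(j+\mu n^2)^{1/2}\|h\p_xU\|_{j,2}+\|\Pi\|_{j,2}\lec\|F\|_{j,2},
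\]
where the middle term is absent if $\mu=0$. Because $|n|\leq j$, this controls every entry of $\sU$. Lemma~\ref{lem_phase} then controls $\sV$.
\end{proof}

\subsection{The growing wave packet}\label{sec_packet}

We need an envelope that is holomorphic on $\OO$. We also need to extend the coefficients in \eqref{structure} to all of $\OO$. Let $\phi_0(x)\coloneqq\exp(-1/(1-x^2))$ for $|x|<1$, and $\phi_0\coloneqq0$ elsewhere. Let $\psi_0\in C_c^\infty(\R;[-5,5])$ satisfy $\psi_0(x)=x$ for $|x|\leq4$. Define the entire functions
\[
\phi\coloneqq\ee^{h^2\p_x^2}\phi_0,\qquad\psi\coloneqq\ee^{h^2\p_x^2}\psi_0 .
\]
We claim that on $\OO$, for all $s\geq0$,
\begin{equation}\label{phipsi}
|\p_x^s\phi|\lec_sd^2E,\qquad|\p_x^s\psi|\lec_s1,\qquad|\p_x^s(\psi(z)-z)|\lec_s\ee^{-1/h}\ \text{ if }|x|\leq3,\qquad|\psi|\leq6 .
\end{equation}

To see this, move the line of integration to $z'=x'+iy(1-|x'|)_+/d(x)$. For $|x'|<1$ this contour lies in the rhombus $|y'|<a(1-|x'|)$. There $\phi_0$ and $\psi_0$ are holomorphic, and $|\p_x^s\phi_0|\lec_s(1-|x'|)^2$. We have $|\im(z-z')|\leq a|x-x'|+h$, so the kernel is $O(h^{-1}\exp(-|x-x'|^2/(8h^2)))$. Together with \eqref{slow}, this gives the first two bounds. The third holds because the heat flow fixes the function $x$, and $\psi_0(x)-x$ vanishes on $[-4,4]$. The last follows from the third when $|x|\leq3$. When $|x|>3$ it follows from the second, since then $|y|<h$.

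Let $\widetilde\sC$ and $\widetilde\sQ$ be obtained from $\sC$ and $\sQ$ by evaluating their coefficients at $(t,\psi(z))$. The new coefficients are holomorphic on $\OO$ and obey the same bounds. Each of their $x$-derivatives is uniformly bounded on $\OO$.

\begin{lemma}[Linear wave packet]\label{lem_packet}
There are $U^\app,\Pi^\app\in X_2$, with components only at $(j,n)=(1,\pm1)$, such that $U^\app$ satisfies \eqref{constraint}, $\Pi^\app$ is a gradient, and the following hold.
\begin{enumerate}
\item[(i)] $\|\sU^\app\|_{X_2}+\|\sV^\app\|_{X_0}\lec1$, and $|\p_x^sU^\app|\lec_{s,N}\ee^{\sigma t}$ for real $x$ and all $s\geq0$.
\item[(ii)] The first entry of $U^\app_{1,1}$ has modulus $\gec1$ for $t\in[-1,0]$ and $x\in[-\frac12,\frac12]$.
\item[(iii)] The error $\RR\coloneqq\LL U^\app+\Pi^\app-\widetilde\sC\sU^\app$ satisfies $\|\RR\|_{X_2}\lec_Nh^{2N+2}$.
\end{enumerate}
\end{lemma}

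\begin{proof}
It suffices to construct the harmonic $n=1$. We take it in the form
\[
U=(Y_1,\ ih\p_xY_1,\ Y_2),\qquad\Pi=(h\p_xP,\ iP,\ 0),
\]
so that \eqref{constraint} holds. Sorting terms by the number of factors $h\p_x$, we write
\[
\LL U+\Pi-\widetilde\sC\sU=\sum_{l=0}^3h^l\EE_l(Y,P).
\]
Each $\EE_l$ is a linear combination of $x$-derivatives of $Y$, $\p_tY$ and $P$. Its coefficients may depend on $k$, but each of their $x$-derivatives is uniformly bounded on $\OO$.

The operator $\EE_0$ contains no $x$-derivatives. Its second entry is $\beta_1Y_1+iP+O(\varepsilon)(Y,P)$. Its first and third entries are
\[
\p_tY-(B-\mu)Y+O(\varepsilon)(Y,P),\qquad B\coloneqq\begin{pmatrix}0&\beta_2\\\beta_3&0\end{pmatrix}.
\]
The matrix $B-\mu$ has eigenvectors $e_\pm=(1,\pm\sigma_0/\beta_2)$ and eigenvalues $\lambda_\pm=\pm\sigma_0-\mu$. These satisfy $\lambda_-<0$ and $\lambda_+\geq\sigma+\sigma_0/10$. Write $Y=Y_+e_++Y_-e_-$. For fixed $z\in\OO$, consider the problem
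\begin{equation}\label{bvp}
\EE_0(Y,P)=f,\qquad Y_+(0)=y_0,\qquad Y_-(-T)=0 .
\end{equation}
If the $O(\varepsilon)$ terms are dropped, we solve it by integrating $Y_+$ backward from $0$ and $Y_-$ forward from $-T$, and then reading off $P$. This gives
\begin{equation}\label{bvpest}
\sup_t\ee^{-\sigma t}\big(|Y|+|\p_tY|+|P|\big)\lec|y_0|+\sup_t\ee^{-\sigma t}|f|,
\end{equation}
uniformly in $T$. For small $\varepsilon$, a Neumann series solves the full problem \eqref{bvp} with the same estimate. It also preserves holomorphic dependence on $z$.

Let $(Y^{(0)},P^{(0)})$ solve \eqref{bvp} with $f=0$ and $y_0=\phi(z)$. Then
\begin{equation}\label{leading}
Y^{(0)}=\phi(z)\big(\ee^{\lambda_+t}e_++O(\varepsilon\ee^{\sigma t})\big).
\end{equation}
For $l\geq1$, let $(Y^{(l)},P^{(l)})$ solve \eqref{bvp} with $y_0=0$ and $f=-\sum_{1\leq l'\leq\min(l,3)}\EE_{l'}(Y^{(l-l')},P^{(l-l')})$. We differentiate \eqref{bvp} in $x$ and use \eqref{bvpest} and \eqref{phipsi}. Induction on $l$ and $s$ gives
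\[
|\p_x^sY^{(l)}|+|\p_x^s\p_tY^{(l)}|+|\p_x^sP^{(l)}|\lec_{s,l}\ee^{\sigma t}d^2E\qquad\text{on }[-T,0]\times\OO .
\]

Take $(Y,P)\coloneqq\sum_{l=0}^{2N+1}h^l(Y^{(l)},P^{(l)})$. Then (iii) holds. The terms that carry a positive power of $h$ are $O_N(h)$ in $X_2$, and so they are negligible for large $k$. Thus (i) follows from the bound on $(Y^{(0)},P^{(0)})$ and Lemma~\ref{lem_phase}. Finally, (ii) follows from \eqref{leading}, because $\phi\to\phi_0$ uniformly on $\R$ as $h\to0$.
\end{proof}

\subsection{The nonlinear profile}\label{sec_profile}

\begin{lemma}[Solvability of the profile equation]\label{lem_profile}
There are $U,\Pi\in X_2$ such that \eqref{constraint} holds, $\Pi$ is a gradient, $U(-T)=\delta U^\app(-T)$, and the functions they represent satisfy
\begin{equation}\label{profile}
\LL U+\Pi=\big(\widetilde\sC+\widetilde\sQ(\sV)\big)\sU\qquad\text{on }[-T,0]\times\R\times\T,
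\end{equation}
with $S$ given by \eqref{defS}. Moreover,
\begin{equation}\label{profilebounds}
\|\sU\|_{X_2}+\|\sV\|_{X_0}\lec\delta,\qquad\|U-\delta U^\app\|_{X_2}\lec\delta^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\RR'\in X_2'$ be obtained from $\RR$ by relabelling its components from $j=1$ to $j=2$. It represents the same function. By \eqref{parameters} and Lemma~\ref{lem_packet}(iii),
\[
\|\RR'\|_{X_2}\leq2\ee^{\sigma T}\|\RR\|_{X_2}\lec_Nk^{2N+1}\Big(\frac T{\varepsilon k}\Big)^{2N+2}.
\]
Hence $\|\RR'\|_{X_2}\leq\delta$ for large $k$.

For $F\in X_2'$, let $(U^F,\Pi^F)$ be given by Lemma~\ref{lem_model}. Put $(U,\Pi)\coloneqq\delta(U^\app,\Pi^\app)+(U^F,\Pi^F)$. Then \eqref{profile} holds provided that
\begin{equation}\label{fixed}
F=-\delta\RR'+\widetilde\sC\sU^F+\widetilde\sQ\big(\delta\sV^\app+\sV^F\big)\big(\delta\sU^\app+\sU^F\big).
\end{equation}
Since $\widetilde\sQ(0)=0$, \eqref{algebra} shows that the right-hand side belongs to $X_2'$.

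We fix $\varepsilon$ so small that the linear map $F\mapsto\widetilde\sC\sU^F$ has norm at most $1/4$. On the ball $\|F\|_{X_2}\leq\delta$, the last term in \eqref{fixed} is $O(\delta^2)$ and has Lipschitz constant $O(\delta)$. This follows from \eqref{algebra}, Lemma~\ref{lem_model} and Lemma~\ref{lem_packet}(i). For small $\delta$, the right-hand side of \eqref{fixed} is therefore a contraction of this ball. Its fixed point satisfies $\|F\|_{X_2}\lec\delta^2$, which gives \eqref{profilebounds}.
\end{proof}

By \eqref{real} and \eqref{profile}, the functions $U$, $\p_tU$, $\Pi$, $S$ and $\p_tS$ are continuous together with all their derivatives in $x$ and $\zeta$.

\subsection{Conclusion of the proof of Theorem~\ref{thm_transfer}}\label{sec_conclusion}

\subsubsection{An exponentially accurate solution}

Let $\chi\in C_c^\infty((-3,3))$ equal $1$ on $[-2,2]$. Let $\p_\zeta^{-1}$ denote the antiderivative with zero mean. Define
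\[
U^\sharp\coloneqq\chi U-\big(0,\ h\chi'\p_\zeta^{-1}U_1,\ 0\big),\qquad P^\sharp\coloneqq\chi\,\p_\zeta^{-1}\Pi_2+\frac1h\int_0^x\chi\langle\Pi_1\rangle\dd x'.
\]
Then $U^\sharp$ satisfies \eqref{constraint}. The gradient associated with $P^\sharp$ is $\Pi^\sharp=\chi\Pi+(h\chi'\p_\zeta^{-1}\Pi_2,0,0)$. We keep the function $S$ of Lemma~\ref{lem_profile} and define $(u^\sharp,p^\sharp)$ by \eqref{phase}--\eqref{defU}. On each side of the annulus $|x|<3$, the field $U^\sharp$ vanishes and $P^\sharp$ depends only on $t$. Thus $(u^\sharp,p^\sharp)$ is defined on all of $\R^2\times\T$, and $\dv u^\sharp=0$.

Let $f\coloneqq\p_tu^\sharp+u^\sharp\cdot\nabla u^\sharp+\nabla p^\sharp-\nu\Delta u^\sharp$. We claim that
\begin{equation}\label{sharpbounds}
G(t)\coloneqq\sum_{s=0}^3k^{-s}\|\nabla^{s+1}u^\sharp(t)\|_{L^\infty}\lec1+\frac\delta h\ee^{\sigma t},\qquad\|f(t)\|_{H^3}\leq k^C\ee^{-a/h}.
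\end{equation}
On profiles, $k^{-1}\nabla$ acts as a combination of $h\p_x-g\p_\zeta$, $\p_\zeta$ and the identity. The coefficients and the matrix $M^{-1}$ are bounded, together with all their derivatives with respect to $h\p_x$. This follows from \eqref{real}, \eqref{profilebounds} and \eqref{coeffs}. Hence
\begin{equation}\label{size}
|(k^{-1}\nabla)^s(u^\sharp-\ou^\nu)|\lec_s\delta\ell\,\ee^{\sigma t}.
\end{equation}
Since $k\ell=1/h$, this gives the bound on $G$.

To estimate $f$, we use Lemma~\ref{lem_structure} in three regions.
\begin{itemize}
\item For $|x|\leq2$, equation \eqref{profile} shows that the only error comes from evaluating the coefficients at $\psi(x)$ instead of $x$. By \eqref{phipsi}, it is $O(\ee^{-1/h})$.
\item For $2\leq|x|\leq3$, every term of \eqref{structure} contains a factor that is linear in $U$, $\p_tU$ or $\Pi$. By \eqref{real} and \eqref{profile}, such a factor is $O(E(x))=O(\ee^{-a/h})$. The other factors are $O(k)$.
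\item For $|x|\geq3$, we have $f=0$.
\end{itemize}
Spatial derivatives cost only powers of $k$, so \eqref{sharpbounds} follows.

If $\DD=\T^3$, we also multiply $\ou^\nu$ by a radial cutoff that is supported in $\{r<\pi\}$ and equals $1$ near the support of $\ou$. The result is still a vortex column, so its nonlinear term is the gradient of a periodic function. The viscous term produces an additional error $O(\ee^{-c/(\nu T)})$, and none if $\nu=0$. Since $1/(\nu T)\gec k^2/T$, the bounds \eqref{sharpbounds} remain valid.

\subsubsection{The exact solution}

Let $u$ solve \eqref{NS} with $u(-T)=u^\sharp(-T)$. The standard energy method \cite[Chapter~3]{MB}, applied to $u-\ou$, gives a smooth local solution for every $\nu\geq0$. It can be continued as long as $\|u-\ou\|_{H^3}$ stays bounded. The difference $v\coloneqq u-u^\sharp$ satisfies
\[
\p_tv+(u^\sharp+v)\cdot\nabla v+v\cdot\nabla u^\sharp+\nabla(p-p^\sharp)=\nu\Delta v-f,\qquad v(-T)=0 .
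\]
Let $y(t)^2\coloneqq\sum_{s=0}^3k^{-2s}\|\nabla^sv(t)\|_{L^2}^2$. In the energy estimate for $y$, the pressure and the top-order transport terms drop out, and the viscous term has a good sign. Every other term that is linear in $v$ has the form
\[
(k^{-l}\nabla^{l+1}u^\sharp)\,(k^{-(s-l)}\nabla^{s-l}v),\qquad 0\leq l\leq s\leq3 .
\]
The term $v\cdot\nabla v$ contributes $O(\|v\|_{H^3}^3)=O(k^9y^3)$ to the derivative of $y^2$. Therefore
\[
y'\leq CG(t)\,y+Ck^9y^2+C\|f\|_{H^3}.
\]
As long as $y\leq k^{-9}$, Gr\"onwall's inequality and \eqref{sharpbounds} give
\[
y(t)\leq CTk^C\exp\Big(CT+\frac{C\delta}h-\frac ah\Big).
\]
We now fix $\delta$ so small that, in addition, $C\delta\leq a/4$. Since $1/h\geq\varepsilon k/T$ and $T=O_N(\log k)$, we obtain
\begin{equation}\label{close}
y(t)\leq\ee^{-a/(2h)}\ll k^{-9}
\end{equation}
for large $k$. By continuity, $u$ is smooth on $[-T,0]$ and satisfies \eqref{close} there. The $L^\infty$ bound on $u$ follows from \eqref{size} and \eqref{close}.

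At $t=-T$ we have $S=0$ and $U=\delta U^\app$. By \eqref{phase} and Lemma~\ref{lem_packet}(i), each spatial derivative then costs at most a factor $O_N(kT)$. Hence
\[
\|u(-T)-\ou\|_{H^N}\lec_N(kT)^N\ee^{-\sigma T}=T^Nk^{-N-1}.
\]
This gives $\|u(-T)-\ou\|_{H^N}\leq k^{-N}$ for large $k$.

\subsubsection{The lower bound}

Let $t\in[-1,0]$ and $\tilde u\coloneqq u(t)-\ou$. Let $\mathcal P$ be the $L^2$-orthogonal projection onto the fields $b(r)\ee^{i(m\theta+\alpha z)}e_r$ with $b$ supported in $|r-r_0|\leq\ell/2$. In this annulus the radial component of $u^\sharp$ is $\ell U_1/\varrho$. By Lemma~\ref{lem_packet}(ii) and \eqref{profilebounds}, its first harmonic in $\zeta$ has modulus $\gec\delta\ell$ when $\delta$ is small. We also have $\|\ou^\nu-\ou\|_{L^2}\lec(\nu T)^{1/2}\lec T^{1/2}/k$. Together with \eqref{size} and \eqref{close}, these facts give
\[
\|\mathcal P\tilde u\|_{L^2}\gec\delta\ell^{3/2},\qquad\|\tilde u\|_{L^2}\lec\delta\ell^{3/2}.
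\]
Since $|m|+|\alpha|\gec k$, integration by parts in $\theta$ or $z$ shows that $\|\mathcal P\|_{H^1\to L^2}\lec k^{-1}$. Thus, for small $c>0$ and large $k$,
\[
\|\mathsf P_{\geq ck}\tilde u\|_{L^2}\geq\|\mathcal P\tilde u\|_{L^2}-\|\mathcal P(1-\mathsf P_{\geq ck})\tilde u\|_{L^2}\geq\|\mathcal P\tilde u\|_{L^2}-C(c+k^{-1})\|\tilde u\|_{L^2}\gec\delta\ell^{3/2}.
\]
The constants $\varepsilon$ and $\delta$ depend only on $\ou$. By the definition of $\ell$, this proves \eqref{transfer}. \qed

\section{Proof of Theorem~\ref{thm_diss}}\label{sec_diss}

\subsection{The dissipation rate}

Apply Theorem~\ref{thm_transfer} with $k\coloneqq(\sigma_0/(10\nu))^{1/2}$ and with $3N$ in place of $N$. For small $\nu$ we have $k^{-3N}\leq\nu^N$ and $1\leq T\lec N\log(1/\nu)$. With $c$ as in that theorem,
\[
\nu\|\nabla u(t)\|_{L^2}^2\geq\frac\nu2\|\nabla(u(t)-\ou)\|_{L^2}^2-\nu\|\nabla\ou\|_{L^2}^2\geq\frac{c^2\sigma_0}{20}\|\mathsf P_{\geq ck}(u(t)-\ou)\|_{L^2}^2-C\nu .
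\]
Hence \eqref{diss} follows from \eqref{transfer}, with a smaller constant.

\subsection{The waiting time}

Let $u$ be any smooth solution with $\|u(0)-\ou\|_{L^2}\leq\nu$, and let $\tilde u\coloneqq u-\ou$. Since $\ou$ is a steady Euler flow,
\[
\frac{\mathrm d}{\mathrm dt}\|\tilde u\|_{L^2}^2+\nu\|\nabla\tilde u\|_{L^2}^2\leq2\|\nabla\ou\|_{L^\infty}\|\tilde u\|_{L^2}^2+\nu\|\nabla\ou\|_{L^2}^2 .
\]
Gr\"onwall's inequality gives
\[
\nu\int_0^t\|\nabla u\|_{L^2}^2\dd t'\lec(\nu^2+\nu t)\exp\big(2t\|\nabla\ou\|_{L^\infty}\big).
\]
For $t\leq\log(1/\nu)/(4\|\nabla\ou\|_{L^\infty})$, the right-hand side is $O(\nu^{1/2}\log(1/\nu))$. This completes the proof of Theorem~\ref{thm_diss}. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor_all}]
Suppose that \eqref{LS} holds at $r_0$. Let $\Omega_1$ and $W_1$ be the first-order Taylor polynomials of $\Omega$ and $W$ at $r_0$. With $\chi$ as in Section~\ref{sec_conclusion} and $b>0$ small, set
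\[
\Omega_*\coloneqq\Omega+\chi\Big(\frac{r-r_0}b\Big)(\Omega_1-\Omega),\qquad W_*\coloneqq W+\chi\Big(\frac{r-r_0}b\Big)(W_1-W).
\]
The corresponding column is within $O(b^{1-\gamma})$ of $\ou$ in $C^{1,\gamma}$. Condition \eqref{LS} at $r_0$ is unchanged, because it involves only the values and first derivatives of the profiles. Near $r_0$ the new profiles $\Omega_*$ and $W_*$ are affine, so Assumptions~\ref{assA} and~\ref{assB} hold. We apply Theorem~\ref{thm_diss} to this column with $N=4$ and use the embedding $H^4\subset C^{1,\gamma}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_finite}]
Fix a column supported in $\{r<\pi\}$ that satisfies both assumptions. Let $c,C$ be its constants in Theorem~\ref{thm_diss}, and put $\lambda\coloneqq\lceil3C\log(1/\nu)\rceil$. Let $u_*$ be the solution on $\T^3\times[0,T]$ given by that theorem with $N=3$ and viscosity $\lambda\nu$. Then $T\leq\lambda$. The field $u(t,X)\coloneqq u_*(\lambda t,\lambda X)$ solves \eqref{NS} on $\T^3\times[0,T/\lambda]$ with viscosity $\nu$. The rescaling preserves the $L^\infty$ norm and the total dissipated energy. Finally, $\|\nabla u(0)\|_{L^\infty}\lec\lambda$.
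\end{proof}

\appendix
\section{Expansion of the equations}\label{app}

Here we prove Lemma~\ref{lem_structure}.

\subsection{The coefficients}

The field $\ou$ is analytic near $X_0\coloneqq(r_0,0)\in\R^2$. Let $b>0$ be small. Let $\chi_0$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $B(X_0,2b)$ and supported in $B(X_0,3b)$. For $X\in\mathbb C^2$ with $|X-X_0|<b/2$, we deform the plane of integration in the heat kernel formula for $\ee^{s\Delta}\ou(X)$ by $X'\mapsto X'+i\chi_0(X')\im X$. On the new surface,
\[
\re\big(X-X'-i\chi_0\im X\big)^2=|\re X-X'|^2-(1-\chi_0)^2|\im X|^2\geq\tfrac12|\re X-X'|^2 .
\]
Hence $\ee^{s\Delta}\ou$ is bounded on this complex ball, uniformly in $s>0$. The heat equation and Cauchy's inequality then give $\ee^{s\Delta}\ou-\ou=O(s)$ on a smaller ball. It follows that $\Omega^\nu-\Omega$ and $W^\nu-W$ are $O(\nu T)$, together with their first derivatives, on a fixed complex disc about $r_0$.

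Set $\Lambda\coloneqq r_0\xi_\theta\Omega+\xi_zW$. Since $\xi\cdot\eta=0$, we have $\Lambda'(r_0)=0$. Under Assumption~\ref{assB}, $\Lambda'$ is a multiple of $\Omega'$ near $r_0$. As $\Omega'(r_0)\neq0$, it then vanishes identically near $r_0$. By \eqref{defg}, for complex $|x|<8$,
\[
\p_tg_0=\Lambda'(r_0+\ell x)+O(k^{-1}+\nu T).
\]
The first term is zero under Assumption~\ref{assB}, and it is $O(\ell)=O(\varepsilon/T)$ otherwise. In both cases $\p_tg_0=O(\varepsilon/T)$ for large $k$.

Let $A^\nu$ be the matrix in \eqref{defA} for the column $\ou^\nu$. We have shown that, for complex $|x|<8$,
\begin{equation}\label{coeffs}
|g_0|+|\p_tg_0|+|\varrho-1|+|\kappa-\xi|+|A^\nu-A(r_0)|\lec\varepsilon .
\end{equation}
By Cauchy's inequality, the same holds for the first two $x$-derivatives of these quantities when $|x|<7$.

\subsection{The equation for the profile}

Let $Jw\coloneqq(-w_\theta,w_r,0)$. On the cylindrical components of a vector field,
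\[
u\cdot\nabla=u_r\p_r+\frac{u_\theta}r(\p_\theta+J)+u_z\p_z,\qquad\Delta=\p_r^2+\frac1r\p_r+\frac1{r^2}(\p_\theta+J)^2+\p_z^2 .
\]
On functions of $(t,x,\zeta)$, the operators $\p_r$, $r^{-1}\p_\theta$ and $\p_z$ become $kD$, $k\kappa_\theta\p_\zeta$ and $k\kappa_z\p_\zeta$, where $D\coloneqq h\p_x-g\p_\zeta$. By \eqref{phase} and \eqref{defU},
\[
(\p_t+u\cdot\nabla)\zeta=\frac1h(\kappa-ge_r)\cdot w-\frac{\p_tS}{h\varrho}=\frac\Xi\varrho .
\]
The left-hand side of \eqref{structure}, divided by $\ell$, therefore equals
\begin{equation}\label{exact}
\begin{split}
&\p_tw+A^\nu w+w_r\p_xw+\frac\Xi\varrho\,\p_\zeta w+\frac\ell r\,w_\theta Jw+e_rDP+\kappa\,\p_\zeta P\\
&\qquad-\mu\Big(D^2+\frac1{kr}D+\Big(\kappa_\theta\p_\zeta+\frac J{kr}\Big)^2+\kappa_z^2\p_\zeta^2\Big)w .
\end{split}
\end{equation}

Call a scalar or a matrix \emph{small} if it has the form $\sC+\sQ(\sV)$ described in Lemma~\ref{lem_structure}. Sums of small quantities are small. So are their products with polynomials in $\sV$ that have bounded holomorphic coefficients. The entries of $\sV$ are small. By \eqref{defg} and \eqref{coeffs}, so are
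\[
g,\quad\p_tg,\quad\p_xg,\quad h^2\p_x^2g,\quad|\kappa|^2-1,\quad(kr)^{-1}.
\]

Let $O$ be the orthogonal matrix with rows $e_r,\xi,\eta$. Let $M_1w\coloneqq\varrho(w_r,\kappa\cdot w,\eta\cdot w)$, so that $M_1=O+O(\varepsilon)$. Let $KU\coloneqq(0,U_1,0)$, so that $K^2=0$. Then
\[
M=(1-gK)M_1,\qquad M^{-1}=M_1^{-1}(1+gK).
\]
Both matrices are affine in $g$ and independent of $\zeta$. Consequently $M-O$, $M^{-1}-O^{\mathsf T}$, $\p_tM^{-1}$, $\p_xM^{-1}$ and $h^2\p_x^2M^{-1}$ are small.

We now substitute $w=M^{-1}U$ in \eqref{exact} and multiply by $M$. Write $\simeq$ for equality up to a small matrix applied to $\sU$. The inviscid terms become
\begin{align*}
M\p_tw&=\p_tU+M(\p_tM^{-1})U\simeq\p_tU,\\
MA^\nu w&\simeq OA(r_0)O^{\mathsf T}U=A_0U,\\
w_rM\p_xw&=\varrho^{-1}\big(\p_xU+M(\p_xM^{-1})U\big)U_1\simeq0,\\
M\big(\varrho^{-1}\Xi\,\p_\zeta w+\ell r^{-1}w_\theta Jw\big)&=\varrho^{-1}\Xi\,\p_\zeta U+\ell r^{-1}w_\theta MJM^{-1}U\simeq0,\\
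M(e_rDP+\kappa\,\p_\zeta P)&=\varrho^{-1}MM^{\mathsf T}\Pi\simeq\Pi .
\end{align*}
For the viscous term, we use the identities
\begin{align*}
D^2&=h^2\p_x^2-2gh\p_x\p_\zeta-h(\p_xg)\p_\zeta+g^2\p_\zeta^2,\\
Mh^2\p_x^2w&=h^2\p_x^2U+2M(h\p_xM^{-1})\,h\p_xU+M(h^2\p_x^2M^{-1})U .
\end{align*}
They show that $h^2\p_x^2U$ occurs with coefficient exactly $-\mu$. They also show that $M$ times the second line of \eqref{exact} is $\simeq-\mu(h^2\p_x^2+\p_\zeta^2)U$. Adding all the terms gives \eqref{structure}. \qed

\end{document}
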